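\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem*{thm1}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\I{\mathbb{I}}
\def\cO{\mathcal{O}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Zb{\overline{\mathbb{Z}}}
\def\Qpb{\overline{\mathbb{Q}}_p}
\def\Gal{\mathrm{Gal}}
\def\Frob{\mathrm{Frob}}
\def\Art{\mathrm{Art}}
\def\Tr{\mathrm{Tr}}
\def\diag{\mathrm{diag}}
\def\eps{\varepsilon}

\begin{document}

\title{Growth of Hecke fields in ordinary families for $U(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}.
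We characterize the ordinary $p$-adic families on a definite unitary group $U(n)$ whose Hecke fields have bounded degree over the cyclotomic field. Suppose that the $U_p$-eigenvalue has bounded degree over $\Q^{ab}$ at a Zariski dense set of classical points of one weight. We prove that the Galois representation of the family is then potentially abelian. Conversely, a potentially abelian family has Hecke fields of bounded degree over $\Q(\mu_{p^\infty})$ in all weights. This extends Hida's horizontal theorem from $GL(2)$ to every rank, with no hypothesis on the residual representation. The main ingredients are an algebraic equation for the traces of Frobenius whose length does not depend on the prime, and a zero estimate for the roots of such equations.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An ordinary $p$-adic family contains infinitely many classical forms of each weight, obtained by varying the nebentypus at $p$. Their Hecke fields grow for a trivial reason, since they contain the values of the nebentypus. The meaningful question is whether they grow over $\Q_\infty=\Q(\mu_{p^\infty})$. For modular forms, the answer is the horizontal theorem of Haruzo Hida (see \cite{H11} and \cite{H14a}):

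\begin{thm1}
Consider an ordinary $p$-adic family of elliptic cusp forms and an infinite set of its members of a fixed weight $k\geq 2$. Their Hecke fields have bounded degree over $\Q_\infty$ if and only if the family has complex multiplication.
\end{thm1}

A family has complex multiplication exactly when its Galois representation is \textit{potentially abelian}, i.e.\ abelian on an open subgroup. In this form the statement makes sense for any group.

Hida later treated Hilbert modular forms, first in one variable \cite{H14a} and then in nearly ordinary families \cite{H16}, and he studied related transcendence questions in \cite{H14b}. Eric Stubley \cite{Stu} applied the horizontal theorem to classical points of weight one. All these results concern $GL(2)$. In higher rank, Sug Woo Shin and Nicolas Templier \cite{ST} proved finiteness and growth theorems for Hecke fields over $\Q$. Those theorems do not separate the growth of the Hecke field from that of the nebentypus. As far as we know, the analogue of Hida's theorem has been open in every rank $n\geq 3$.

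Here we prove it for definite unitary groups of any rank. Let $F$ be a CM field and let $G$ be a definite unitary group in $n\geq2$ variables over $F^+$, split above an odd prime $p$, under the usual hypotheses recalled in section \ref{forms}. Let $\I$ be an irreducible component of the ordinary Hecke algebra. It is finite over the Iwasawa algebra of a group $\Delta\cong\Z_p^{d}$, and it comes with three objects:

$\bullet$ a semisimple $n$-dimensional Galois representation $\rho_\I$;

$\bullet$ an element $U\in\I$, the product of the normalized Hecke operators at $p$;

$\bullet$ a Hecke field $\Q(x)$ for each classical point $x$.

Hida argues with Weil numbers and a rigidity lemma for formal tori, in order to show that Frobenius eigenvalues are essentially monomials $c[\delta]$ with $\delta\in\Delta$. We work with the larger class of functions which are algebraic over the abstract group algebra $\Qpb[\Delta]$. Bounded degree leads to this class through theorems of Loxton and Monsky. This first step follows earlier ideas. Dvornicich and Zannier \cite{DZ} combined Loxton's theorem with the description of torsion points on subvarieties of tori. Stubley \cite{Stu} proved a one-variable rigidity result for bounded sums of roots of unity, and used it to carry bounds on Hecke fields from one weight to the others. We also borrow from \cite{H11} the idea that $U$ controls the whole Hecke field, and from \cite{Stu} the count of ordinary Galois conjugates.

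The remaining difficulty is that an algebraic equation for each trace of Frobenius says little about the Galois image, because the solutions of such equations are dense in the Iwasawa algebra. Our main point is that the number of terms in the equation is bounded \textbf{independently of the prime}. We obtain this by varying the weight, which turns the exponents $\delta$ into Weil numbers of bounded degree and bounded divisor. The equations then pass from Frobenius elements to the whole Galois group. A zero estimate shows that the Galois image is a $p$-adic Lie group, and the variation of the weight forces the family to be potentially abelian. The Ramanujan conjecture is not used.

We arrive at the following result (theorem \ref{main}).

\begin{thm1}
The following conditions are equivalent.
\begin{enumerate}
\item For some weight $\lambda$ and some $D$, the classical points $x$ of weight $\lambda$ with $[\Q^{ab}(x(U)):\Q^{ab}]\leq D$ are Zariski dense in $\I$.
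\item $U$ is algebraic over the fraction field of $\Qpb[\Delta]$.
\item $\rho_\I$ is potentially abelian.
\item $U^N=c[\delta]$ for some $N\geq1$, $c\in\Qpb^\times$ and $\delta\in\Delta$.
\item The degree $[\Q_\infty\Q(x):\Q_\infty]$ is bounded on the set of all classical points of $\I$.
\end{enumerate}
\end{thm1}

We prove the same statement for subfamilies in a regular direction of weight space. For a one-variable family which is not potentially abelian, it says that in each weight only finitely many members have degree at most $D$ over $\Q^{ab}$ (corollary \ref{count}).

Section \ref{families} recalls ordinary families and bounds their classical eigenvalues. Section \ref{rigidity} contains the statements about Iwasawa functions, and uses no automorphic forms. Section \ref{image} proves the key implication $(2)\Rightarrow(3)$. In section \ref{applications} we finish the proof and describe what is left open.

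\section{Ordinary families on definite unitary groups}
\label{families}

\subsection{algebraic forms}
\label{forms}
Let $p$ be an odd prime. We regard $\Qb$ as a subfield of $\Qpb$, and write $\Zb$ for the ring of algebraic integers and $\chi$ for the $p$-adic cyclotomic character. The \textit{house} of an algebraic number is the largest absolute value of its complex conjugates.

We use the setting of \cite[\S2]{Ger}. Let $F$ be a CM field with maximal totally real subfield $F^+$, and let $\mathbf c\in G_{F^+}$ be a complex conjugation. Assume that $F/F^+$ is unramified at all finite places and split at all places $v|p$, and choose a place $\tilde v$ of $F$ above each $v|p$. Let $G/F^+$ be a unitary group for $F/F^+$ in $n\geq2$ variables, compact at infinity and quasi-split at all finite places. For a place $w$ of $F$ split over a place $v$ of $F^+$, we have the usual identification $G(F_v^+)\cong GL_n(F_w)$. At $v|p$ we take $w=\tilde v$.

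Let $E\subset\Qb$ be the Galois closure of $F$. Let $L\subset\Qpb$ be a finite extension of $\Q_p$ containing $E$, with ring of integers $\cO$. The letter $\tau$ runs over the embeddings $F\to E$ which induce one of the places $\tilde v$. A \textit{dominant weight} is a tuple of integers $\lambda=(\lambda_{\tau,j})$ with $\lambda_{\tau,1}\geq\dots\geq\lambda_{\tau,n}$. We put $\|\lambda\|=\sum|\lambda_{\tau,j}|$, and denote by $V_\lambda$ the representation of $\mathrm{Res}_{F^+/\Q}G$ over $E$ with highest weight $\lambda$.

Write $\A_f$ for the finite adeles of $F^+$. For a compact open subgroup $K\subset G(\A_f)$, the space of algebraic forms (see \cite{Gro}) is
\[S_\lambda(K)=\{f:G(\A_f)/K\to V_\lambda\mid f(\gamma g)=\gamma f(g)\text{ for all }\gamma\in G(F^+)\}.\]
It is a finite dimensional $E$-vector space. If $KtK=\coprod t_iK$, we put $([KtK]f)(g)=\sum_i f(gt_i)$.

Fix a sufficiently small tame level $K^p=\prod_{v\nmid p} K_v$. Fix a finite set $S$ of rational primes, containing $p$, outside which $K_v$ is hyperspecial, and equal to $GL_n(\cO_{F_w})$ if $v$ is split. For $b\geq1$, let $K(b)$ be the product of $K^p$ with the groups of matrices in $GL_n(\cO_{F_{\tilde v}})$ which are upper unipotent modulo $\tilde v^b$. Let $T_0$ be the diagonal torus of $\prod_{v|p}GL_n(\cO_{F_{\tilde v}})$, and let $T_1$ be its subgroup of elements congruent to $1$ modulo $p$. For a diagonal element $t$ of $\prod_{v|p} GL_n(F_{\tilde v})$, set
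\[\kappa_\lambda(t)=\prod_{\tau,j}\tau(t_j)^{-\lambda_{\tau,n+1-j}}.\]

Choose $\varpi_v\in F$ which is a uniformizer at $\tilde v$. With $K=K(b)$ and $1\leq j\leq n$, the following operators commute:

$\bullet$ $T_{w,j}=[K\diag(\varpi_w1_j,1_{n-j})K]$, where $w$ is prime to $S$ and split over $F^+$, and $\varpi_w$ is a uniformizer of $F_w$;

$\bullet$ $U_{v,j}=\kappa_\lambda(\alpha_{v,j})[K\alpha_{v,j}K]$, where $v|p$ and $\alpha_{v,j}=\diag(\varpi_v1_j,1_{n-j})\in GL_n(F_{\tilde v})$;

$\bullet$ $\langle t\rangle=\kappa_\lambda(t)[KtK]$, where $t\in T_0$.

The operators $T_{w,j}$, $U_{v,j}$ and $[KtK]$ are defined over $E$. We put $U=\prod_{v,j}U_{v,j}$. A system of eigenvalues is \textit{ordinary} if its value on $U$ is a $p$-adic unit.

\subsection{size of Hecke eigenvalues}

\begin{lem}
\label{size}
Fix a dominant weight $\lambda$, and let $b\geq1$ vary.

(1) There is an integer $N\geq1$ such that all eigenvalues of $NU$ on $S_\lambda(K(b))$ are algebraic integers of bounded house.

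(2) Let $w$ be as above, with residue characteristic $q$. The eigenvalues of $T_{w,1}+T_{w^{\mathbf c},1}$ on $S_\lambda(K(b))$ are totally real and of bounded house. They become algebraic integers after multiplication by $q^{\|\lambda\|}$.
\end{lem}

\begin{proof}
Take any embedding $E\to\mathbb C$. The compact group $G(F^+\otimes\mathbb R)$ preserves a hermitian product on $V_\lambda\otimes\mathbb C$. Integrating it over $G(F^+)\backslash G(\A_f)$ gives a product for which right translations are unitary. So $[KtK]$ has norm at most $\#(KtK/K)$, and its adjoint is $[Kt^{-1}K]$. For our operators $\#(KtK/K)$ is independent of $b$. The identifications at $w$ and $w^{\mathbf c}$ differ by the inverse transpose, so $T_{w^{\mathbf c},1}$ is the adjoint of $T_{w,1}$. As the embedding was arbitrary, the archimedean assertions follow.

Now let $\mathfrak l$ be a place of $E$ above a prime $l$. Embed $V_\lambda$ in a tensor product of $\|\lambda\|$ factors, each of which is a standard representation or its dual. In each factor over $E_{\mathfrak l}$ choose a $K_l$-stable lattice, taking the standard lattice for factors belonging to the place of the Hecke operator under consideration. This gives a $K_l$-stable lattice $M\subset V_\lambda\otimes E_{\mathfrak l}$. The forms with $f(g)\in g_lM$ for all $g$ make up a lattice in $S_\lambda(K)\otimes E_{\mathfrak l}$.

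Let $t$ be the diagonal element defining $T_{w,1}$ or $U_{v,j}$. If $t_l=1$, then $[KtK]$ preserves this lattice of forms. Otherwise $l\,t_l^{\pm1}$ preserves the standard lattice, and so $l^{\|\lambda\|}[KtK]$ preserves the lattice of forms. This proves the integrality assertions, since the factors $\kappa_\lambda(\alpha_{v,j})\in E^\times$ do not depend on $b$.
\end{proof}

\subsection{the ordinary Hecke algebra}
We need the following facts from Hida theory. They are taken from Geraghty \cite[\S\S2.3--2.7]{Ger}.

\begin{thm}
\label{hida}
There is a reduced commutative $\cO[[T_1]]$-algebra $\T$, finite and torsion free as a module, and generated by elements $T_{w,j}$, $T_{w,n}^{-1}$, $U_{v,j}$ and $\langle t\rangle$. An element $t\in T_1$ acts as $\langle t\rangle$, and the following hold.

(1) Let $\lambda$ be dominant and let $\eps$ be a finite order character of $T_1$. The $\cO$-algebra maps $x:\T\to\Qpb$ which restrict to $\eps\kappa_\lambda$ on $T_1$ are exactly the ordinary systems of eigenvalues in $\bigcup_bS_\lambda(K(b))\otimes_E\Qpb$ with this restriction.

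(2) For such an $x$ there is a continuous semisimple representation $\rho_x:G_F\to GL_n(\Qpb)$, unramified outside $S$, with $\rho_x^{\mathbf c}\cong\rho_x^\vee\chi^{1-n}$. The characteristic polynomial of $\rho_x(\Frob_w)$ is
\[Y^n+\sum_{j=1}^n(-1)^j(Nw)^{j(j-1)/2}x(T_{w,j})Y^{n-j}.\]

(3) There is a continuous $n$-dimensional pseudocharacter $\Theta:G_F\to\T$ with $x\circ\Theta=\mathrm{tr}\,\rho_x$ for all such $x$. Its restriction to $G_{F_{\tilde v}}$ is $\sum_{j=1}^n\chi^{1-j}\psi_{v,j}$, where the characters $\psi_{v,j}$ are given by
\[\psi_{v,j}(\Art(u))=\langle\diag(1_{j-1},u,1_{n-j})\rangle\quad(u\in\cO_{F_{\tilde v}}^\times),\qquad \psi_{v,j}(\Art(\varpi_v))=U_{v,j}/U_{v,j-1},\]
with $U_{v,0}=1$.
\end{thm}

The pseudocharacter in (3) is obtained by gluing the traces in (2). The description at $p$ is proved in \cite[\S2.7]{Ger} at the points of regular weight and Iwahori level. These points are Zariski dense, so the description holds over $\T$.

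\subsection{families}
\label{deffamily}
Let $\Delta$ be a free $\Z_p$-module of finite rank, written multiplicatively. The ring $\Lambda(\Delta)=\cO[[\Delta]]\otimes_\cO\Qpb$ is a normal domain. It contains the abstract group algebra $\Qpb[\Delta]$, whose elements are the \textbf{finite} sums $\sum c_\delta[\delta]$. A continuous character $\kappa:\Delta\to\Qpb^\times$ extends to $\Lambda(\Delta)$.

Let $\I\supset\Lambda(\Delta)$ be a domain, finite over $\Lambda(\Delta)$. A \textit{point} of $\I$ is a $\Qpb$-algebra map $\I\to\Qpb$ lying above such a character. A set of points is \textit{dense} if no nonzero element of $\I$ vanishes on it. By taking norms, we see that a set is dense if and only if the set of characters below it is dense. The finite order characters are dense. In a finite partition of a dense set, one of the parts is dense.

Fix dominant weights $\lambda_0,\mu_1,\dots,\mu_k$. We assume that $\mu=\mu_1+\dots+\mu_k$ is regular at some embedding, i.e.\ $\mu_{\tau,1}>\dots>\mu_{\tau,n}$ for at least one $\tau$. Let $\mathcal N$ be the monoid generated by the $\mu_i$, and put
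\[\Delta=T_1\Big/\bigcap_i\ker(\kappa_{\mu_i}),\qquad\Lambda=\Lambda(\Delta).\]
The group $\Delta$ embeds in $(1+p\cO)^k$, so it is free over $\Z_p$, say of rank $d$. We map $\cO[[T_1]]$ to $\Lambda$ by $[t]\mapsto\kappa_{\lambda_0}(t)[t]$.

A \textit{family} is a quotient $\I$ of $\T\otimes_{\cO[[T_1]]}\Lambda$ by a minimal prime. It is finite over $\Lambda$, and it contains $\Lambda$ by the going-down theorem. Two cases are of main interest:

$\bullet$ If $\lambda_0=0$ and the $\mu_i$ generate the monoid of dominant weights, then $\Delta=T_1$, and the families are the irreducible components of $\T\otimes_\cO\Qpb$.

$\bullet$ If $k=1$ and $\mu_\tau$ is independent of $\tau$, then $d=1$, and we get one-variable families.

After enlarging $L$, we may assume that $\I=\I_0\otimes_\cO\Qpb$, where $\I_0$ is the image of $\T$. We keep the names $U$, $T_{w,j}$ and $\Theta$ for their images in $\I_0$. Let $\Omega$ be an algebraic closure of the fraction field of $\I$. By \cite[Theorem 1]{Tay}, $\Theta$ is the trace of a semisimple representation $\rho_\I:G_F\to GL_n(\Omega)$.

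A point $x$ of $\I$ is \textit{classical of weight} $\lambda_0+\nu$ if it lies above $\eps\kappa_\nu$, where $\nu\in\mathcal N$ and $\eps$ has finite order. Its \textit{Hecke field} $\Q(x)$ is the number field generated by all $x(T_{w,j})$ and $x(U_{v,j})$. The classical points of each weight are dense. The kernel of a semisimple representation in characteristic zero consists of the $h$ such that $gh$ and $g$ have the same trace for all $g$. Therefore
\begin{equation}
\label{kernel}
\ker\rho_\I=\bigcap_{x\in\Sigma}\ker\rho_x
\end{equation}
for any dense set $\Sigma$ of classical points.

We will use the following change of coordinates. To \textit{normalize at} $\nu$ means to replace the elements $[\delta]\in\I$ by $\kappa_\nu(\delta)^{-1}[\delta]$. After this change, the points of weight $\lambda_0+\nu$ lie above finite order characters, and a coefficient $c$ in front of $[\delta]$ becomes $c\,\kappa_\nu(\delta)$.

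\section{Rigidity of Iwasawa functions}
\label{rigidity}

In this section $\Delta$ is any free $\Z_p$-module of finite rank, $\Lambda=\Lambda(\Delta)$, and $\I\supset\Lambda$ is any domain finite over $\Lambda$. We call an element of $\I$ \textit{algebraic} if it is algebraic over the fraction field of $\Qpb[\Delta]$.

\subsection{bounded degree gives an equation}
We use three known results.

$\bullet$ (Loxton \cite{Lox}.) An algebraic integer in $\Q^{ab}$ is a sum of roots of unity whose number is bounded in terms of its house.

$\bullet$ (Mann \cite{Man}.) Suppose that $\sum_{i=1}^s\pm\xi_i=0$, where the $\xi_i$ are roots of unity and no proper nonempty subsum vanishes. Then the order of each $\xi_i/\xi_j$ divides the product of the primes up to $s$.

$\bullet$ (Monsky \cite{Mon}; see also Serban \cite{Ser}.) Let $\Gamma$ be a free $\Z_p$-module of finite rank and let $\Phi\in\Lambda(\Gamma)$. The finite order characters at which $\Phi$ vanishes form a finite union of sets $\eta\,\Gamma_0^\perp$. Here $\eta$ has finite order, $\Gamma_0$ is a direct summand of $\Gamma$, and $\Gamma_0^\perp$ is the group of finite order characters trivial on $\Gamma_0$.

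\begin{prop}
\label{equation}
Let $a\in\I$, and let $\Sigma$ be a dense set of points lying above finite order characters. Suppose that the values $x(a)$, $x\in\Sigma$, are algebraic integers of bounded house and of degree at most $D$ over $\Q^{ab}$. Then $a$ is integral over $\Zb[\Delta]$. If $a\in\Lambda$, it is a root of a monic polynomial in $\Zb[\Delta][Y]$ of degree at most $D$.
\end{prop}

\begin{proof}
Let $f_a\in\Lambda[Y]$ be the minimal polynomial of $a$ over the fraction field of $\Lambda$. For $x\in\Sigma$, let $P_x$ be the minimal polynomial of $x(a)$ over $\Q^{ab}$. Its coefficients are integers of $\Q(x(a))\cap\Q^{ab}$ of bounded house. By Loxton's theorem, each coefficient $\beta$ has a shortest expression $\beta=\sum_i\xi_i$ as a sum of roots of unity, whose length is at most a constant $B$.

We first bound the prime-to-$p$ parts of the $\xi_i$. Specializing $f_a$ shows that $x(a)$ has bounded degree over $\Q_p(\mu_{p^\infty})$. So there is an integer $f\geq1$, independent of $x$, such that $\beta$ is fixed by the automorphism $\varphi$ of $\Q^{ab}$ which is trivial on $\mu_{p^\infty}$ and raises roots of unity of order prime to $p$ to the power $p^f$. Split the relation $\sum\xi_i-\sum\varphi(\xi_i)=0$ into minimal vanishing subsums. As the expression for $\beta$ is shortest, each subsum contains terms of both kinds. Let $M$ be the product of the primes up to $2B$. By Mann's theorem, $\varphi$ permutes the set $\{\xi_i^M\}$. Hence the prime-to-$p$ part of $\xi_i$ has order dividing $M(p^{f\cdot B!}-1)$.

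After passing to a dense subset of $\Sigma$, we therefore have one monic polynomial $Q_0\in\Zb[z_1,\dots,z_s][Y]$, of degree at most $D$, such that
\[P_x(Y)=Q_0(\zeta_x;Y)\quad\text{with }\zeta_x\in\mu_{p^\infty}^s\]
for all $x\in\Sigma$. Put $\Gamma=\Delta\times\Z_p^s$, and view the $z_i$ as the elements of $\Lambda(\Gamma)$ given by the standard basis of $\Z_p^s$. The resultant $\Phi=\mathrm{Res}_Y(f_a,Q_0)\in\Lambda(\Gamma)$ vanishes at each character $(x|_\Delta,\zeta_x)$. By Monsky's theorem, after shrinking $\Sigma$ again, these characters lie in one set $\eta\,\Gamma_0^\perp$ on which $\Phi$ vanishes. Thus $\Phi$ is killed by
\[\Lambda(\Gamma)\longrightarrow\Lambda(\Gamma/\Gamma_0),\qquad[\gamma]\mapsto\eta(\gamma)[\gamma].\]

If $\delta\in\Delta\cap\Gamma_0$, then $[\delta]-\eta(\delta)$ vanishes on $\Sigma$, so $\delta=1$. Hence $\Delta$ embeds in $\Gamma/\Gamma_0$. Let $\Delta_1$ be its saturation. Compose the above map with a projection $\Gamma/\Gamma_0\to\Delta_1$, and then twist by a finite order character of $\Delta_1$ extending $\eta^{-1}|_\Delta$. We get a $\Lambda$-algebra map $\Lambda(\Gamma)\to\Lambda(\Delta_1)$ which kills $\Phi$ and sends each $z_i$ into $\Zb[\Delta_1]$. The image $Q\in\Zb[\Delta_1][Y]$ of $Q_0$ satisfies $\mathrm{Res}_Y(f_a,Q)=0$.

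So some root of $f_a$ is integral over $\Zb[\Delta_1]$, and hence over $\Zb[\Delta]$, because $\Delta_1/\Delta$ is finite. Since $f_a$ is irreducible, the same holds for $a$.

If $a\in\Lambda$, then $Q(a)=0$. The ring $\Lambda(\Delta_1)$ is free over $\Lambda$ on representatives of $\Delta_1/\Delta$. Keeping only the terms of $Q$ with exponent in $\Delta$ gives the required polynomial.
\end{proof}

\subsection{coefficients of the equation}
A \textit{relation} for $a\in\I$ is a nonzero polynomial $R=\sum c_{i,\delta}[\delta]Y^i\in\Qpb[\Delta][Y]$ with $R(a)=0$. We call it \textit{shortest} if it has the least possible number of nonzero coefficients $c_{i,\delta}$, and if moreover $c_{i,1}=1$ for some $i$. Every algebraic element has a shortest relation.

\begin{lem}
\label{algebraic}
Let $R$ be a shortest relation for $a\in\I$. Suppose that $x(a)\in\Qb$ for a dense set of points $x$ lying above finite order characters. Then the coefficients of $R$ lie in $\Qb$.
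\end{lem}

\begin{proof}
Apply a $\Qb$-linear projection $\Qpb\to\Qb$ to the coefficients of $R$, and call the result $R'$. At the given points, the numbers $x([\delta]a^i)$ are algebraic, so $R'(a)$ vanishes there. Hence $R'(a)=0$. The polynomial $R-R'$ has fewer terms than $R$, so it is zero.
\end{proof}

\begin{lem}
\label{minimal}
Let $a\in\Lambda$, let $N\geq1$, and let $\Sigma$ be a dense set of finite order characters. Suppose that the values $\eps(a)$, $\eps\in\Sigma$, are totally real numbers in $N^{-1}\Zb$, of bounded house and of degree at most $D$ over $\Q_\infty$. Then $a$ is algebraic, and its minimal polynomial over the fraction field of $\Qpb[\Delta]$ has the form
\[P=Y^e+\sum_{i<e}\sum_\delta c_{i,\delta}[\delta]Y^i\in\Qb[\Delta][Y].\]
Moreover:

(1) $e\leq D$ and $N^Dc_{i,\delta}\in\Zb$;

(2) the $c_{i,\delta}$ together generate an extension of $\Q_\infty$ of degree at most $D$;

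(3) $\iota(c_{i,\delta})=c_{i,\delta^{-1}}$ for every complex conjugation $\iota\in G_\Q$.
\end{lem}

\begin{proof}
By proposition \ref{equation}, $Na$ is a root of a monic polynomial of degree at most $D$ over $\Zb[\Delta]$. The ring $\Zb[\Delta]$ is integrally closed in the fraction field of $\Qpb[\Delta]$. Indeed, $\Delta$ is a union of finitely generated free abelian groups, and the corresponding statement holds for Laurent polynomial rings. So the minimal polynomial of $Na$ has coefficients in $\Zb[\Delta]$. This gives the form of $P$ and (1).

Let $\sigma\in G_\Q$ act on $\Qb[\Delta]$ by $c[\delta]\mapsto\sigma(c)[\delta^{\chi(\sigma)}]$. This action commutes with evaluation at finite order characters. Hence $\sigma(\eps(a))$ is a root of $\eps(P^\sigma)$ for all $\eps\in\Sigma$.

Suppose that $P$ has $D+1$ distinct conjugates $P^{\sigma_i}$ with $\sigma_i\in\Gal(\Qb/\Q_\infty)$. They are monic and irreducible over the fraction field of $\Qb[\Delta]$, so their pairwise resultants are nonzero. Choose $\eps\in\Sigma$ at which none of these resultants vanishes. Then the $D+1$ numbers $\sigma_i(\eps(a))$ are distinct, a contradiction. This proves (2).

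Finally $\iota$ fixes each $\eps(a)$, so $P^\iota(a)$ vanishes on $\Sigma$. Thus $P^\iota(a)=0$ and $P^\iota=P$. Since $\chi(\iota)=-1$, this is (3).
\end{proof}

\begin{rem}
Algebraicity cannot be improved to a monomial formula at this stage. For a prime $q$ and $\delta\neq1$, consider a root of $Y^2-([\delta]+[\delta^{-1}])Y+q$. Its values above finite order characters are Weil $q$-numbers of degree at most $2$ over $\Q_\infty$, but no power of it is a monomial. This is why we treat all primes together in section \ref{image}.
\end{rem}

\subsection{a zero estimate}
For $D,B\geq1$, let $\mathcal X(D,B)$ be the set of elements of $\cO[[\Delta]]$ which are roots of a polynomial
\begin{equation}
\label{short}
Y^e+\sum_{j=1}^Bc_j[\delta_j]Y^{i_j},\qquad 0\leq i_j<e\leq D,\quad c_j\in\cO,\quad\delta_j\in\Delta.
\end{equation}

\begin{lem}
\label{zero}
(1) The set $\mathcal X(D,B)$ is closed in $\cO[[\Delta]]$.

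(2) Let $\mathfrak p\subset\Lambda$ be the kernel of a character. If $a\in\mathcal X(D,B)$, $m\in\cO$ and $a-m\in\mathfrak p^{B+1}$, then $a=m$.
\end{lem}

\begin{proof}
There are finitely many choices for $e$ and the $i_j$. For each choice, the solutions $(a,c_j,\delta_j)$ form a closed subset of the compact space $\cO[[\Delta]]\times\cO^B\times\Delta^B$. This gives (1).

For (2), suppose that $a\neq m$. Expand (\ref{short}) in powers of $Y-m$, and let $f$ be the lowest nonzero coefficient. It is a linear combination of $[1],[\delta_1],\dots,[\delta_B]$. Since $\Lambda$ is a domain, $a-m$ divides $f$, and so $f\in\mathfrak p^{B+1}$.

After a twist we may assume that $\mathfrak p$ is the augmentation ideal. Write $f=\sum b_j[\gamma_j]$ with at most $B+1$ distinct $\gamma_j$. Choose a continuous homomorphism $\ell:\Delta\to\Z_p$ which separates them. The map $[\delta]\mapsto(1+X)^{\ell(\delta)}$ from $\Lambda$ to $\Qpb[[X]]$ sends $\mathfrak p$ into $(X)$. Hence
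\[\sum_jb_j\binom{\ell(\gamma_j)}{i}=0\qquad(0\leq i\leq B).\]
By the Vandermonde determinant all $b_j$ vanish, a contradiction.
\end{proof}

\section{From the $U_p$-eigenvalue to the Galois image}
\label{image}

We return to a family $\I$ as in section \ref{deffamily}. Throughout this section we assume that $U\in\I$ is algebraic. We will show that $\rho_\I$ is potentially abelian.

\subsection{bounding all Hecke fields}

\begin{prop}
\label{fields}
There are a constant $D_0$ and a nonzero $f\in\Lambda$ such that
\[[\Q_\infty\Q(x):\Q_\infty]\leq D_0\]
for every classical point $x$, of any weight, with $x(f)\neq0$. If $U^N=c[\delta]$, we can take $f=1$.
\end{prop}

\begin{proof}
Let $R=\sum c_{i,\delta}[\delta]Y^i$ be a shortest relation for $U$, and let $f$ be its leading coefficient as a polynomial in $Y$. If $U^N=c[\delta]$, we take $R=Y^N-c[\delta]$, which is shortest because $U\neq0$.

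Normalize at $\nu=0,\mu_1,\dots,\mu_k$ and apply lemma \ref{algebraic}. We find that each nonzero $c_{i,\delta}$ is algebraic, and so are the corresponding numbers $\kappa_{\mu_j}(\delta)$. Let $E_1\supset E$ be a number field containing all of them. For every classical point $x$, the polynomial $x(R)$ has coefficients in $E_1\Q_\infty$. So if $x(f)\neq0$, then $x(U)$ has degree at most $\deg R$ over $E_1\Q_\infty$.

Let $\sigma\in G_\Q$ fix $E_1\Q_\infty(x(U))$. As $\sigma$ fixes $E$, it carries the eigenvalues of $T_{w,j}$, $U_{v,j}$ and $[KtK]$ given by $x$ to another system of eigenvalues in the same space of forms. The new system has the same value on $U$, so it is ordinary. It has the same restriction to $T_1$, because $\sigma$ fixes $\mu_{p^\infty}$. By theorem \ref{hida}(1), it is a point of $\T$ in the same fibre as $x$.

If $\T$ is generated by $h$ elements as an $\cO[[T_1]]$-module, a fibre has at most $h$ points. So we can take $D_0=h\cdot\deg R\cdot[E_1:\Q]$.
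\end{proof}

\subsection{equations of bounded length}
Let $r$ be the degree of $\I$ over $\Lambda$, and let $\Tr:\I\to\Lambda$ be the trace. It restricts to an $\cO[[\Delta]]$-linear map $\I_0\to\cO[[\Delta]]$. Let $x$ be a point above a character $\kappa$. Extend $x$ to the integral closure of $\Lambda$ in $\Omega$, and compose with the $r$ embeddings of $\I$ into $\Omega$ over $\Lambda$. We obtain points $x_1=x,x_2,\dots,x_r$ above $\kappa$ such that
\begin{equation}
\label{trace}
\kappa(\Tr(a))=\sum_{i=1}^rx_i(a)\qquad\text{for all }a\in\I.
\end{equation}

Define a continuous function
\[\theta:G_F\longrightarrow\cO[[\Delta]],\qquad\theta(g)=\Tr\big(\Theta(g)+\Theta(\mathbf cg\mathbf c)\big).\]
It is the trace of a representation over $\Omega$ of dimension $m=2rn$.

\begin{prop}
\label{uniform}
There are constants $D$ and $B$ such that $\theta(g)\in\mathcal X(D,B)$ for every $g\in G_F$.
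\end{prop}

\begin{proof}
Let $w$ be a place of $F$, prime to $S$ and split over $F^+$, with residue characteristic $q$. Put
\[a=\theta(\Frob_w)=\Tr(T_{w,1}+T_{w^{\mathbf c},1}).\]
These places have density one. By the Chebotarev theorem and lemma \ref{zero}(1), it is enough to show that $a\in\mathcal X(D,B)$ with $D$ and $B$ independent of $w$.

Take $D=D_0^r$, with $D_0$ and $f$ as in proposition \ref{fields}. For $\nu\in\mathcal N$, the characters $\kappa=\eps\kappa_\nu$ with $\kappa(f)\neq0$ are dense. By (\ref{trace}), proposition \ref{fields} and lemma \ref{size}(2), the values $\kappa(a)$ satisfy the hypotheses of lemma \ref{minimal} with $N=q^{\|\lambda_0\|+\|\nu\|}$. The case $\nu=0$ gives the minimal polynomial
\[P=Y^e+\sum c_{i,\delta}[\delta]Y^i\]
of $a$, with $e\leq D$. Normalizing at $\nu$, we see that for every $\nu\in\mathcal N$ the numbers $c_{i,\delta}\kappa_\nu(\delta)$ satisfy (1), (2) and (3) of that lemma.

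The group $\Gal(\Qpb/L)$ fixes $a$, so it fixes $P$. Together with (1) and $q\neq p$, this shows that $c_{i,\delta}\in\cO$. It remains to bound the number of $\delta$ which occur in $P$.

Suppose that $c=c_{i,\delta}\neq0$, and put $\gamma=\kappa_{\mu_j}(\delta)$ for some $j$. Apply (1) with $\nu=s\mu_j$. It says that
\[q^{D\|\lambda_0\|}c\cdot\big(q^{D\|\mu_j\|}\gamma\big)^s\in\Zb\qquad\text{for all }s\geq0.\]
Hence $q^{D\|\mu_j\|}\gamma$ is an algebraic integer. By (3), $\delta^{-1}$ also occurs in $P$, so the same holds for $\gamma^{-1}$. Comparing (3) for $\nu=0$ and $\nu=\mu_j$ gives $\iota(\gamma)=\gamma^{-1}$ for every complex conjugation $\iota$. In summary,
\begin{equation}
\label{weil}
q^{D\|\mu_j\|}\gamma^{\pm1}\in\Zb,\quad\text{and every conjugate of $\gamma$ has absolute value }1.
\end{equation}

Let $E_w$ be the number field generated by all these $\gamma$, for all $j$ and all $\delta$ occurring in $P$. By (2) for $\nu=0,\mu_1,\dots,\mu_k$, we have
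\[[E_w:E_w\cap\Q_\infty]=[E_w\Q_\infty:\Q_\infty]\leq D^{k+1}.\]
On the other hand $E_w\subset L$, and $p$ is totally ramified in $\Q_\infty$. So $[E_w\cap\Q_\infty:\Q]\leq[L:\Q_p]$. Thus $[E_w:\Q]\leq D'=D^{k+1}[L:\Q_p]$.

By (\ref{weil}), the divisor of $\gamma$ in $E_w$ is supported on the primes above $q$. There are at most $D'$ of these, and the multiplicities have absolute value at most $DD'\|\mu_j\|$. By Kronecker's theorem, two elements of $E_w$ which satisfy (\ref{weil}) and have the same divisor differ by a root of unity. This root of unity lies in the finite group $\mu(L)$. So for each $j$, the number $\kappa_{\mu_j}(\delta)$ takes at most
\[\#\mu(L)\cdot\big(2DD'\|\mu_j\|+1\big)^{D'}\]
values. This bound does not involve $w$. By the definition of $\Delta$, the numbers $\kappa_{\mu_j}(\delta)$ determine $\delta$, and the proposition follows.
\end{proof}

\subsection{the image is a Lie group}

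\begin{prop}
\label{lie}
There is a compact $p$-adic Lie quotient $\mathcal G$ of $G_F$ through which $\rho_x$ factors for every classical point $x$ of $\I$.
\end{prop}

\begin{proof}
The right translates of $\theta$ are matrix coefficients of a finite dimensional representation. So they span a finite dimensional space over the fraction field of $\cO[[\Delta]]$. Choose a basis $\theta_1=\theta,\theta_2,\dots,\theta_s$ consisting of translates, and choose $g_1,\dots,g_s\in G_F$ with $y=\det(\theta_i(g_j))\neq0$. Let $\pi(g)$ be the matrix of right translation by $g$ in this basis. By Cramer's rule, the entries of $y\pi(g)$ lie in $\cO[[\Delta]]$ and depend continuously on $g$.

Choose a continuous character $\Delta\to\cO^\times$ at which $y$ does not vanish, and let $\mathfrak p_0$ be its kernel in $\cO[[\Delta]][1/p]$. With $B$ as in proposition \ref{uniform}, put
\[A=\cO[[\Delta]][1/p]\big/\mathfrak p_0^{B+1}.\]
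This is a finite dimensional local $L$-algebra in which $y$ is a unit. Thus $\pi$ induces a continuous homomorphism $G_F\to GL_s(A)$. Let $\mathcal G$ be its image and $H$ its kernel. The group $\mathcal G$ is a compact $p$-adic Lie group.

Let $g\in H$. Evaluating the translate of $\theta$ by $g$ at the identity gives $\theta(g)\equiv\theta(1)=m$ modulo $\mathfrak p_0^{B+1}$. By proposition \ref{uniform} and lemma \ref{zero}(2), we get $\theta(g)=m$.

Now let $x$ be a classical point above $\kappa$. By (\ref{trace}), $\kappa\circ\theta$ is the trace of the semisimple representation $\bigoplus_i(\rho_{x_i}\oplus\rho_{x_i}^{\mathbf c})$, which contains $\rho_x$. Its restriction to the normal subgroup $H$ is semisimple and has constant trace. Hence this restriction is trivial.
\end{proof}

\subsection{varying the weight}

\begin{prop}
\label{abelian}
The representation $\rho_\I$ is potentially abelian.
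\end{prop}

\begin{proof}
Put $\mathfrak g=\mathrm{Lie}(\mathcal G)\otimes\Qpb$. Recall that $\mu=\sum\mu_i$ is regular at some embedding, and let $\tilde v$ be the place which this embedding induces. The integers $m_j=\sum_{\tau|\tilde v}\mu_{\tau,n+1-j}$ are then pairwise distinct. Choose $g\in G_{F_{\tilde v}}$ lifting $\Art(1+p)$, and let $X\in\mathfrak g$ be the logarithm of its image in $\mathcal G$.

Let $x$ be a classical point of weight $\lambda_0+M\mu$. By theorem \ref{hida}(3), the eigenvalues of $d\rho_x(X)=\log\rho_x(g)$ are
\begin{equation}
\label{eigen}
b_j-Mm_j\log(1+p)\qquad(1\leq j\leq n),
\end{equation}
where the $b_j$ depend neither on $x$ nor on $M$.

Let $\mathcal D$ be the set of all differences of two eigenvalues of $X$ in an irreducible representation of $\mathfrak g$ of dimension at most $n$. It contains $0$, and it is finite. Indeed, the radical of $\mathfrak g$ acts by scalars in an irreducible representation, and a Levi subalgebra has only finitely many representations of dimension at most $n$. Fix $M\geq0$ such that the differences of the numbers (\ref{eigen}) with distinct indices all lie outside $\mathcal D$.

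For every $x$ of this weight, the irreducible constituents of $d\rho_x$ then have dimension one, and they are pairwise distinct. Moreover $d\rho_x$ is semisimple: its socle is stable under $\mathcal G$, so it has a $\mathcal G$-stable complement, and this complement has zero socle. Thus $d\rho_x$ is the sum of $n$ distinct characters, and $\mathcal G$ permutes the $n$ corresponding lines.

Let $\mathcal G_0$ be the intersection of the open subgroups of $\mathcal G$ of index at most $n!$. It is open, because $\mathcal G$ is topologically finitely generated. The group $\rho_x(\mathcal G_0)$ is abelian for every $x$ of weight $\lambda_0+M\mu$. These points are dense. By (\ref{kernel}), $\rho_\I$ is abelian on the preimage of $\mathcal G_0$.
\end{proof}

\section{Applications}
\label{applications}

\subsection{growth of Hecke fields}
We now put the pieces together.

\begin{thm}
\label{main}
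Let $\I$ be a family as in section \ref{deffamily}. The following conditions are equivalent.
\begin{enumerate}
\item For some $\lambda\in\lambda_0+\mathcal N$ and some $D$, the classical points $x$ of weight $\lambda$ with $[\Q^{ab}(x(U)):\Q^{ab}]\leq D$ are dense.
\item $U$ is algebraic over the fraction field of $\Qpb[\Delta]$.
\item $\rho_\I$ is potentially abelian.
\item $U^N=c[\delta]$ for some $N\geq1$, $c\in\Qpb^\times$ and $\delta\in\Delta$.
\item The degree $[\Q_\infty\Q(x):\Q_\infty]$ is bounded on the set of all classical points of $\I$.
\end{enumerate}
\end{thm}

\begin{proof}
For $(1)\Rightarrow(2)$, normalize at $\lambda-\lambda_0$ and apply proposition \ref{equation} to the multiple of $U$ given by lemma \ref{size}(1). The implication $(2)\Rightarrow(3)$ is proposition \ref{abelian}, and $(4)\Rightarrow(5)$ is contained in proposition \ref{fields}. The implication $(5)\Rightarrow(1)$ is clear.

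It remains to prove $(3)\Rightarrow(4)$. Let $F'/F$ be a finite Galois extension such that $\rho_\I(G_{F'})$ is abelian. Then $\rho_\I|_{G_{F'}}$ is a sum of characters. The ring $\I_0$ is local with finite residue field. So by theorem \ref{hida}(2), the $\rho_x$ have only finitely many semisimplified reductions. Enlarging $F'$, we may assume that every $\rho_x(G_{F'})$ is a pro-$p$ group.

By (\ref{kernel}), $\rho_\I|_{G_{F'}}$ now factors through the Galois group of an abelian pro-$p$ extension of $F'$ unramified outside $S$. By class field theory, the inertia groups above $p$ generate an open subgroup of this Galois group.

Let $\mathcal M\subset\Omega^\times$ be the group of elements which have a positive power of the form $c[\delta]$. By theorem \ref{hida}(3), the eigenvalues of $\rho_\I$ on inertia above each $\tilde v$ lie in $\mathcal M$. The same holds above $\tilde v^{\mathbf c}$, since $\Theta(\mathbf cg\mathbf c)=\chi(g)^{1-n}\Theta(g^{-1})$. For any $g\in G_F$, some positive power of $\rho_\I(g)$ is a product of commuting images of inertia elements above $p$. So all eigenvalues of $\rho_\I(g)$ lie in $\mathcal M$. Taking for $g$ a lift of $\Art(\varpi_v)$, we get $U_{v,j}/U_{v,j-1}\in\mathcal M$ for all $v$ and $j$. Hence $U\in\mathcal M$.
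\end{proof}

\begin{cor}
\label{count}
Suppose that $\I$ has one classical point whose Galois representation is not potentially abelian. Fix $\nu\in\mathcal N$ and $D\geq1$. Among the $p^{sd}$ characters $\eps$ of $\Delta$ of order dividing $p^s$, only $O(p^{s(d-1)})$ admit a point $x$ above $\eps\kappa_\nu$ with
\[[\Q^{ab}(x(U)):\Q^{ab}]\leq D.\]
In particular, if $d=1$, only finitely many points of weight $\lambda_0+\nu$ satisfy this bound.
\end{cor}

\begin{proof}
By (\ref{kernel}), $\rho_\I$ is not potentially abelian. By theorem \ref{main}, the characters $\eps$ in question are zeros of one nonzero element of $\Lambda$. By Monsky's theorem, they lie in finitely many sets $\eta\,\Delta_0^\perp$, with $\Delta_0$ a nontrivial direct summand of $\Delta$. Each such set contains at most $p^{s(d-1)}$ characters of order dividing $p^s$. Finally, there are only finitely many points above each character.
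\end{proof}

\subsection{further questions}
We point out two things which are not proved here.

First, for $GL(2)$ Hida's theorem has a refinement \cite{H16}: the eigenvalue of a single tame operator already has unbounded degree, for a set of primes of density one. Our argument does not give this in higher rank. We need the operator $U$ in proposition \ref{fields}, where it keeps the Galois conjugates ordinary.

Second, for $d>1$ we show that the points of bounded degree are not dense, but we do not describe their Zariski closure. One may expect it to be explained by twisting and by potentially abelian constituents. The obstacle is that this closure could lie above a formal subtorus of weight space along which no classical weight varies, so that the proof of proposition \ref{uniform} does not apply to it.

\end{document}
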